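\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}

\title{A Super-Logarithmic Lower Bound for\\ Weighted Range Counting in the Group Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In weighted 2D range counting, we store $n$ weighted points in the plane so that the total weight inside a query rectangle can be computed quickly. Weighted color counting on a line, with flat or hierarchical categories, is at least as hard as this problem. Without weights, linear space and $O(\log n)$ query time have been available since the 1980s. With weights, linear space solutions need about $\log^2 n$ time, and the known lower bounds do not exceed $\log n$.

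We show that linear space and logarithmic query time cannot both be achieved in the group model. Here a data structure stores $S$ arbitrary linear combinations of the weights, and every answer is a signed sum of at most $Q$ stored values. We prove that $Q\ge(\log n)^{1+\Omega(n/S)}$ whenever $S$ is below a small constant times $n\log\log n$. In particular, $O(\log n)$ query time requires $\Omega(n\log\log n)$ space. If a query uses each stored value $O(1)$ times, the exponent is arbitrarily close to $1+n/S$, which is optimal for $S=(1+o(1))n$. The same bounds hold for weighted 1D color counting and for weighted hierarchical color counting on caterpillars.
\end{abstract}

\section{Introduction}\label{sec:intro}
A range tree with stored prefix sums solves weighted range counting in the plane with $O(n\log n)$ space and $O(\log n)$ query time. When all weights are one, Chazelle~\cite{Cha88} showed how to compress it to linear space at no loss in time. For general weights, his linear space solution takes $O(\log^{2+\eps}n)$ time. Whether weights really force such a slowdown is a long-standing question.

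Afshani, Killmann and Larsen~\cite{AKL} met this question when they introduced hierarchical categories into colored searching. They proved that hierarchical color counting on generalized caterpillars is equivalent to weighted 2D range counting. It therefore inherits the barrier that the product of space and query time is stuck at $n\log^2 n$, up to $\log\log n$ factors. As they point out, no lower bound supports this barrier: the known bound is the one that already holds without weights.

We prove that a slowdown is necessary when answers are formed by adding and subtracting stored values, regardless of which values are stored.

\subsection{Problem Definitions and Motivations}
A point $q$ \emph{dominates} a point $p$ if $p_x\le q_x$ and $p_y\le q_y$.

\begin{problem}[weighted 2D dominance counting]\label{prob:dom}
Store a set $P\subset\R^2$ of $n$ weighted points so that, for a query point $q$, we can compute the total weight of the points that $q$ dominates.
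\end{problem}

A lower bound for Problem~\ref{prob:dom} also holds for rectangle queries.

\begin{problem}[weighted 1D hierarchical color counting (HCC)~\cite{AKL}]\label{prob:hcc}
Let $\G$ be a DAG whose vertices are weighted categories, with edges directed from sub-categories to super-categories. Store a set of points on a line, each labeled by a category. For a query interval, compute the total weight of the categories reachable from the labels in the interval.
\end{problem}

When $\G$ has no edges, this is weighted 1D colored range counting (CRC).

In both problems, the answer to a query $q$ is $\langle\chi_q,w\rangle$, where $w$ is the vector of weights and $\chi_q$ is the $0/1$ vector of the points (or categories) to be counted. We work in the following static group model.

\begin{definition}\label{def:model}
A data structure with \emph{space} $S$ consists of real vectors $g_1,\dots,g_S$, called \emph{generators}, and of a vector $\lambda_q\in\Z^S$ for every query $q$, such that
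\[
  \chi_q=\sum_{k=1}^S\lambda_{q,k}\,g_k .
\]
Its \emph{query time} is $Q=\max_q\|\lambda_q\|_1$, and its \emph{multiplicity} is $\Delta=\max_q\|\lambda_q\|_\infty$.
\end{definition}

In other words, the data structure stores the values $\langle g_k,w\rangle$, and each answer is a sum of at most $Q$ terms of the form $\pm\langle g_k,w\rangle$, with repetitions allowed. The generators may depend on the point set in any way, and they may have arbitrary supports and coefficients. Preprocessing is free, and so is finding $\lambda_q$. Stored input weights count toward $S$. In Problem~\ref{prob:dom} we always have $S\ge n$, since the vectors $\chi_q$ span $\R^P$. Range trees have multiplicity one.

\subsection{Previous and Other Related Results}
Unweighted 2D range counting can be solved on a word RAM with $O(n)$ space and $O(\log n/\log\log n)$ query time~\cite{JMS}. For weights, keeping only some of the prefix sums of a range tree gives $SQ=O(n\log^2n)$ for $2n\le S\le n\log n$ in the model above; see~\cite{Afs} and Appendix~\ref{app:upper}.

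In the semigroup model, which forbids subtraction, Chazelle~\cite{Cha90} proved $Q=\Omega(\log n/\log(2S/n))$ for Problem~\ref{prob:dom}. Afshani~\cite{Afs} addressed the question of whether $O(n)$ space and $O(\log n)$ time are possible in that model. He ruled this out for 3-sided queries by showing $SQ=\Omega(n\log n\log\log n)$. Both proofs use the fact that a generator must lie inside any query that uses it, which fails once subtraction is allowed.

With subtraction, P\u{a}tra\c{s}cu~\cite{Pat07,Pat11} proved $Q=\Omega(\log n/\log\log n)$ for space $n\log^{O(1)}n$, in both the group model and the cell probe model. The standard technique for such bounds, cell sampling, stops at $\Omega(\log n/\log(2S/n))$ for every problem with polynomially many queries. Dvir, Golovnev and Weinstein~\cite{DGW} discuss this logarithmic barrier and relate it to matrix rigidity.

The closest earlier work is by Golovnev, Posobin, Regev and Weinstein~\cite{GPRW}. Using Diophantine approximation and compressed sensing, they obtained a polynomial lower bound for linear space in the group model. Their ranges are specially constructed convex polygons with many facets, so their result does not apply to rectangles.

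More is known outside the static setting. Chazelle~\cite{Cha97} showed that $n$ offline rectangle queries require $\Omega(n\log\log n)$ group operations, and super-logarithmic bounds are known for dynamic range counting~\cite{Pat07,Lar12,LWY,Ko}. Those arguments charge for computing or updating the stored values, which is free here.

\subsection{Our Results}
Our main result is the following trade-off. Logarithms are binary.

\begin{theorem}\label{thm:main}
For every $0<\eps<1$ there is a $c>0$ with the following property. For every sufficiently large $n$, there is a set of $n$ points in the plane on which every data structure for weighted dominance counting with space $S\le c\,n\log\log n$ satisfies
\[
  \text{(i)}\quad Q\ \ge\ (\log n)^{1+(1-\eps)\frac{n}{2S}}
  \qquad\text{and}\qquad
  \text{(ii)}\quad \Delta Q\ \ge\ (\log n)^{1+(1-\eps)\frac{n}{S}} .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
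The following hold for weighted 2D dominance counting on worst-case point sets.
\begin{itemize}
\item Space $O(n)$ requires query time $\log^{1+\Omega(1)}n$.
\item Query time $O(\log n)$ requires space $\Omega(n\log\log n)$.
\item With constant multiplicity, space $(1+o(1))n$ requires query time $\log^{2-o(1)}n$. The exponent $2$ is optimal.
\end{itemize}
\end{corollary}

In Section~\ref{sec:color} we transfer Theorem~\ref{thm:main} to weighted 1D CRC and to weighted HCC on caterpillars.

We do not prove the full barrier $SQ\ge n\log^{2-o(1)}n$. We reach it only at $S=(1+o(1))n$ with constant multiplicity. Our bounds are also specific to Definition~\ref{def:model}, where a coefficient of magnitude $k$ costs $k$. They do not cover queries that reuse intermediate results to build large coefficients, and they are not cell probe bounds.

\subparagraph{The approach.}
We add up the answers to a random batch of $r=O(n\log\log n/\log n)$ queries. If $Q$ is close to $\log n$, then the batch uses a typical generator only a few times, so the vector $\sum_q\chi_q$ has little entropy. This holds whatever the generators are.

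We then construct points and batches for which this vector has almost $\frac12\log\log n$ bits of entropy per point. Its entry at a point $p$ is the number of queries that dominate $p$. So we exchange the roles of points and queries, and view the batch as the input of an \emph{unweighted} counting problem. We encode $\Theta(r\log r)$ independent bits in the positions of the $r$ queries, in such a way that each count is, up to a fixed offset and sign, the sum of the bits on a path in a butterfly graph. The main work is to show that $n$ such path sums are almost as unpredictable as independent binomial variables.

Several ingredients have earlier sources. The correspondence between butterflies and rectangles is due to P\u{a}tra\c{s}cu~\cite{Pat11}. Batches with disjoint butterfly paths are the meta queries of Larsen, Weinstein and Yu~\cite{LWY}. Our encoding is a base-6 variant of the description of binary nets by independent bits~\cite{WY,BF}. Entropy arguments in the group model go back to Chazelle~\cite{Cha97}. The path sum bound is a structured form of the coin weighing problem of Erd\H{o}s and R\'enyi~\cite{ER}, and its proof uses the standard Fourier approach to Littlewood--Offord inequalities.

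\section{Technical preliminaries}\label{sec:tech}
We write $H$ for Shannon entropy and $[\,\cdot\,]$ for the indicator of a condition. We need two standard facts. The first is a form of Shearer's inequality~\cite{CGFS}.

\begin{lemma}\label{lem:shearer}
Let $X=(X_1,\dots,X_m)$ be a random bit string. Let $J$ be an independent random set that contains each index with probability $p$. Then $\E_J\,H(X_J)\ge p\,H(X)$.
\end{lemma}
\begin{proof}
For fixed $J$, we have $H(X_J)\ge\sum_{i\in J}H(X_i\mid X_1,\dots,X_{i-1})$. Take the expectation over $J$.
\end{proof}

\begin{lemma}\label{lem:int}
Let $\Lambda$ be a random vector in $\Z^S$, and suppose that $\E\|\Lambda-y\|_1\le\mu S$ for some fixed $y\in\R^S$. Then $H(\Lambda)\le S\log(11(1+\mu))$.
\end{lemma}
\begin{proof}
Let $\nu(x)=\exp(-\|x-y\|_1/(1+\mu))/Z$ be normalized to be a distribution on $\Z^S$. Summing two geometric series in each coordinate gives
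\[
  Z\le\Big(\frac{2}{1-\exp(-1/(1+\mu))}\Big)^S\le(4(1+\mu))^S .
\]
By Gibbs' inequality, $H(\Lambda)\le\E\log(1/\nu(\Lambda))\le\log Z+S\log e$. Finally, $4e<11$.
\end{proof}

\subparagraph{The butterfly.}
Let $\Sigma=\{0,1,\dots,5\}$ and let $h$ be a positive integer. A pair $z=(a,b)$ of strings in $\Sigma^h$ describes a \emph{path} from $b$ to $a$ with $h$ steps, where step $i$ overwrites the digit $b_i$ by $a_i$. A \emph{switch} of level $i$ is a triple $(i,u,v)$ with $u\in\Sigma^{i-1}$ and $v\in\Sigma^{h-i}$. In step $i$, the path $z$ passes the switch
\[
  s_i(z)=(i,\ a_1\cdots a_{i-1},\ b_{i+1}\cdots b_h).
\]
There are $m=h6^{h-1}$ switches. A \emph{setting} $\sigma$ assigns a bit to each switch, and it defines the \emph{path sums}
\[
  f_\sigma(z)=\sum_{i=1}^h[a_i=b_i=1]\cdot\sigma(s_i(z))\ \in\{0,\dots,h\}.
\]

A \emph{random path} is obtained by drawing the pairs $(a_i,b_i)$ independently from the following distribution:
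\begin{equation}\label{eq:pairs}
\begin{aligned}
  &(1,1),\ (1,3),\ (3,1),\ (3,3)&&\text{with probability $1/12$ each,}\\
  &(0,4),\ (4,0),\ (2,5),\ (5,2)&&\text{with probability $1/6$ each.}
\end{aligned}
\end{equation}
A path is \emph{admissible} if it uses only these pairs. The distribution is designed so that $a_i$ and $b_i$ are each uniform in $\Sigma$, while $(1,1)$ is the only possible pair in $\{0,1,2\}^2$.

Let $J(z)=\{s_i(z): b_i\in\{1,3\}\}$. For a random path, $|J(z)|$ is binomial with parameters $h$ and $1/3$. Each switch belongs to $J(z)$ with probability exactly $6^{-(h-1)}/3=h/(3m)$.

\section{Path Sums in the Butterfly}\label{sec:paths}
In this section we show that a suitable collection of path sums has large joint entropy. Every $o(1)$ term here is bounded by a function of $h$ alone that tends to zero.

\begin{theorem}\label{thm:paths}
For every $n$ there are admissible paths $z_1,\dots,z_n$, not necessarily distinct, such that a uniformly random setting $\sigma$ satisfies
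\[
  H\big(f_\sigma(z_1),\dots,f_\sigma(z_n)\big)\ \ge\ \Big(1-\frac{3n\log(h+1)}{m}-o(1)\Big)\frac n2\log h .
\]
\end{theorem}
\begin{proof}
We choose the paths at random and reveal their sums one at a time. The revealed sums can correlate the bits of $\sigma$ in complicated ways, so we rely on the randomness of the next \emph{path}. We proceed in two steps.

For settings $\sigma$ and $\sigma'$, let $d_{\sigma,\sigma'}(z)$ be the number of switches in $J(z)$ on which they differ.

\begin{claim}\label{cl:anti}
For any two fixed settings $\sigma,\sigma'$ and a random path $z$,
\[
  \Pr\big[f_\sigma(z)=f_{\sigma'}(z)\text{ and }d_{\sigma,\sigma'}(z)\ge h/100\big]=O\big(\sqrt{(\log h)/h}\,\big).
\]
\end{claim}
\begin{proof}
Write $\delta=\sigma-\sigma'$, $D=f_\sigma(z)-f_{\sigma'}(z)$ and $d=d_{\sigma,\sigma'}(z)$. Fix $\theta\in[-\pi,\pi]$, put $\gamma=\cos(\theta/4)>0$, and consider the complex polynomial
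\[
  \Phi(\zeta)=\E\big[e^{\ii\theta D}\zeta^{d}\big].
\]
We express it using matrices $T_1,\dots,T_h$ whose rows and columns are indexed by $\Sigma^h$. For a switch $s=(i,u,v)$ and digits $\alpha,\beta$, the entry of $T_i$ in row $u\alpha v$ and column $u\beta v$ is
\[
  6\Pr[(a_i,b_i)=(\alpha,\beta)]\cdot e^{\ii\theta\,\delta(s)[\alpha=\beta=1]}\cdot\zeta^{\,|\delta(s)|\,[\beta\in\{1,3\}]}.
\]
All other entries are zero. Since $T_i$ changes only digit $i$, the entry $(a,b)$ of $T_h\cdots T_1$ is the product of the entries along the path $(a,b)$. Hence
\[
  \Phi(\zeta)=6^{-h}\,\mathbf 1^{\top}T_h\cdots T_1\mathbf 1 .
\]

By~\eqref{eq:pairs}, each $T_i$ is block diagonal after reordering the indices. It has one $2\times2$ block for each switch of level $i$ and each of the digit sets $\{0,4\}$, $\{2,5\}$ and $\{1,3\}$. Every block is one of
\[
  \begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
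  \frac12\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad
  \zeta M\quad\text{with}\quad M=\frac12\begin{pmatrix}e^{\pm\ii\theta}&1\\1&1\end{pmatrix}.
\]
The first two have spectral norm one. The largest eigenvalue of $M^*M$ is
\[
  \frac{2+|1+e^{\ii\theta}|}{4}=\frac{1+\cos(\theta/2)}2=\gamma^2 .
\]
So on the circle $|\zeta|=1/\gamma$, every $T_i$ has norm at most one. As $\|\mathbf 1\|_2^2=6^h$, we get $|\Phi(\zeta)|\le1$ on this circle. Cauchy's estimate for the coefficients of $\Phi$ now gives
\[
  \big|\E\big[e^{\ii\theta D}\,[d=k]\big]\big|\le\gamma^k\le\exp(-k\theta^2/32)\qquad\text{for all }k.
\]
We sum over the at most $h$ integers $k\in[h/100,h]$ and apply Fourier inversion to the integer $D$:
\[
  \Pr[D=0,\ d\ge h/100]\le\frac1{2\pi}\int_{-\pi}^{\pi}\min\big\{1,\ h\exp(-h\theta^2/3200)\big\}\,d\theta .
\]
The integrand is at most $1/h$ when $|\theta|\ge80\sqrt{(\ln h)/h}$, and the claim follows.
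\end{proof}

Next we show that a random path sum remains unpredictable as long as most of the entropy of the setting remains.

\begin{claim}\label{cl:one}
Let $\sigma$ be a random setting with an arbitrary distribution, and write $H(\sigma)=(1-\eta)m$. For an independent random path $z$,
\[
  H\big(f_\sigma(z)\mid z\big)\ge(1-3\eta-o(1))\,\tfrac12\log h .
\]
\end{claim}
\begin{proof}
Let $\sigma'$ be an independent copy of $\sigma$, and define
\begin{align*}
  \psi(\sigma,z)&=\Pr\nolimits_{\sigma'}\big[f_{\sigma'}(z)=f_\sigma(z)\big],\\
  \psi_{\rm far}(\sigma,z)&=\Pr\nolimits_{\sigma'}\big[f_{\sigma'}(z)=f_\sigma(z)\text{ and }d_{\sigma,\sigma'}(z)\ge h/100\big],\\
  \psi_{\rm near}(\sigma,z)&=\Pr\nolimits_{\sigma'}\big[d_{\sigma,\sigma'}(z)<h/100\big].
\end{align*}
Then $H(f_\sigma(z)\mid z)=\E\log(1/\psi)$ and $\psi\le\psi_{\rm far}+\psi_{\rm near}$. Claim~\ref{cl:anti} gives $\E\,\psi_{\rm far}=O(\sqrt{(\log h)/h})$. By Markov's inequality,
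\begin{equation}\label{eq:far}
  \Pr\big[\psi_{\rm far}>(\log h)/\sqrt h\,\big]=o(1).
\end{equation}

To bound $\psi_{\rm near}$, fix $z$ and let $J=J(z)$. Call $\xi\in\{0,1\}^J$ \emph{crowded} if, with probability more than $1/h$, the restriction $\sigma'_J$ is at Hamming distance less than $h/100$ from $\xi$. Thus $\psi_{\rm near}>1/h$ exactly when $\sigma_J$ is crowded. The sum of these probabilities over all $\xi$ is the size of a Hamming ball, which is at most $\sum_{k\le h/100}\binom hk\le2^{0.081h}$. For large $h$, there are therefore at most $h2^{0.081h}\le2^{h/8}$ crowded strings.

Let $\kappa(z)$ be the probability that $\sigma_J$ is crowded. Conditioning on whether this happens gives
\[
  H(\sigma_J)\le1+\kappa(z)\,h/8+(1-\kappa(z))\,|J| .
\]
If $|J|\ge h/4$, this implies $\kappa(z)\le\frac8h(|J|-H(\sigma_J)+1)$. The right-hand side is nonnegative for every $z$.

Now let $z$ be random. We have $\E|J|=h/3$, and $\Pr[|J|<h/4]=o(1)$ by Chebyshev's inequality. Lemma~\ref{lem:shearer} gives $\E_z H(\sigma_J)\ge(1-\eta)h/3$. Consequently,
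\begin{equation}\label{eq:near}
  \Pr[\psi_{\rm near}>1/h]=\E\,\kappa(z)\le\frac8h\Big(\frac{\eta h}3+1\Big)+o(1)\le3\eta+o(1).
\end{equation}
By~\eqref{eq:far} and~\eqref{eq:near}, we have $\psi\le2(\log h)/\sqrt h$ with probability at least $1-3\eta-o(1)$. On that event $\log(1/\psi)\ge(1-o(1))\frac12\log h$, and outside it $\log(1/\psi)\ge0$.
\end{proof}

To finish the proof, let $\sigma$ be uniform, let $z_1,\dots,z_n$ be independent random paths, and put $F_j=f_\sigma(z_j)$. Let $W_j=(z_1,F_1,\dots,z_{j-1},F_{j-1})$. The paths after $z_j$ are independent of $(\sigma,z_1,\dots,z_j)$, so the chain rule gives
\[
  H(F_1,\dots,F_n\mid z_1,\dots,z_n)=\sum_{j=1}^nH(F_j\mid z_j,W_j).
\]
Each $F_i$ takes at most $h+1$ values, so $H(\sigma\mid W_j)\ge m-n\log(h+1)$. Conditioned on any value of $W_j$, the path $z_j$ is still a random path independent of $\sigma$, and Claim~\ref{cl:one} applies. Its bound is affine in $\eta$, and the average of $\eta$ over $W_j$ is at most $n\log(h+1)/m$. Hence every term of the sum is at least
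\[
  \Big(1-\frac{3n\log(h+1)}m-o(1)\Big)\frac12\log h .
\]
Some choice of $z_1,\dots,z_n$ attains at least the average entropy.
\end{proof}

\section{Weighted Range Counting in the Plane}\label{sec:plane}
We now realize the path sums geometrically and prove Theorem~\ref{thm:main}.

\subsection{A Reduction from Path Sums}
Paths will become input points, and a setting will become a batch of $r=6^h$ queries. For $a,b\in\Sigma^h$, let
\[
  X(a)=\sum_{i=1}^ha_i6^{h-i}\qquad\text{and}\qquad Y(b)=\sum_{i=1}^hb_i6^{i-1}.
\]
Note that $X$ treats the first digit as the most significant, while $Y$ treats the last digit as the most significant.

\subparagraph{The points.}
Given admissible paths $z_1,\dots,z_n$, we map $z_j=(a,b)$ to
\[
  p_j=\Big(X(a)+\frac j{n+1},\ Y(b)+\frac j{n+1}\Big).
\]
These points are distinct. A query $q$ with integer coordinates dominates $p_j$ if and only if $X(a)<q_x$ and $Y(b)<q_y$.

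\subparagraph{The queries.}
Given a setting $\sigma$, place one token on every string in $\Sigma^h$ and move the tokens in $h$ steps. In step $i$, for every switch $(i,u,v)$ whose bit is one, exchange the tokens on $u0v$ and $u2v$. All other tokens stay where they are. A token that starts on $b$ and ends on $a$ defines the query $q_\sigma(b)=(X(a),Y(b))$. Let
\[
  N_\sigma=\sum_{b\in\Sigma^h}\chi_{q_\sigma(b)},
\]
so that $N_\sigma(p)$ is the number of queries in the batch that dominate $p$.

\begin{lemma}\label{lem:geo}
For every setting $\sigma$ and every $j$, we have $N_\sigma(p_j)=N_{\mathbf 0}(p_j)-f_\sigma(z_j)$, where $\mathbf 0$ is the all-zero setting.
\end{lemma}
\begin{proof}
Let $z_j=(a,b)$. Take any setting in which the switch $s=(i,u,v)$ has bit zero, and change that bit to one. It suffices to show that $N_\sigma(p_j)$ decreases by one if $s=s_i(z_j)$ and $a_i=b_i=1$, and is unchanged otherwise.

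Only the two tokens that are on $u0v$ and $u2v$ just before step $i$ are affected. Suppose that, before the change, they travel from $b'$ to $a'$ and from $b''$ to $a''$, respectively. Steps before $i$ do not touch the digits $i,\dots,h$, so $b'$ ends with $0v$ and $b''$ ends with $2v$. Steps after $i$ do not touch the digits $1,\dots,i$, so $a'$ begins with $u0$ and $a''$ begins with $u2$. In particular, $X(a')<X(a'')$ and $Y(b')<Y(b'')$.

After the change, the two tokens have exchanged destinations. Thus the queries $(X(a'),Y(b'))$ and $(X(a''),Y(b''))$ are replaced by the other two corners of the rectangle that they span. By inclusion--exclusion, $N_\sigma(p_j)$ decreases by
\[
  [X(a')\le X(a)<X(a'')]\cdot[Y(b')\le Y(b)<Y(b'')].
\]
If this product is one, then $a$ begins with $u$, $b$ ends with $v$, and $a_i,b_i\in\{0,1,2\}$. So $s=s_i(z_j)$, and admissibility forces $a_i=b_i=1$. Conversely, if $s=s_i(z_j)$ and $a_i=b_i=1$, then both factors are one.
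\end{proof}

The queries of a random batch are not independent. For part (ii) of Theorem~\ref{thm:main}, we need to know that sums over the batch still have small variance.

\begin{lemma}\label{lem:var}
Let $\sigma$ be uniformly random. For every real function $\phi$ on queries,
\[
  \Var\Big(\sum_{b\in\Sigma^h}\phi(q_\sigma(b))\Big)\le2\sum_{b\in\Sigma^h}\Var\big(\phi(q_\sigma(b))\big).
\]
\end{lemma}
\begin{proof}
Reveal the bits of $\sigma$ one at a time, in order of increasing level. Let $D_{s,b}$ be the change in the conditional expectation of $\phi(q_\sigma(b))$ when the bit of $s=(i,u,v)$ is revealed. At that moment, the position of every token just before step $i$ is already known. Unless the token from $b$ is on $u0v$ or $u2v$, its destination does not depend on the bit of $s$, whatever the remaining bits are. So for every outcome and every $s$, at most two of the numbers $D_{s,b}$ are nonzero. Martingale differences are orthogonal, and therefore
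\[
  \Var\Big(\sum_b\phi(q_\sigma(b))\Big)=\sum_s\E\Big(\sum_bD_{s,b}\Big)^2\le2\sum_b\sum_s\E D_{s,b}^2=2\sum_b\Var\big(\phi(q_\sigma(b))\big).\qedhere
\]
\end{proof}

\subsection{The Lower Bound}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h$ be the smallest positive integer for which
\[
  m=h6^{h-1}\ge\frac{12}\eps\,n\log(h+1).
\]
Then $h=\Theta(\log n)$. By minimality, $r=6^h\le Kn\log\log n/\log n$ for a constant $K$ that depends only on $\eps$.

Take the paths of Theorem~\ref{thm:paths} and the corresponding points $p_1,\dots,p_n$, and let $\sigma$ be uniformly random. By Lemma~\ref{lem:geo}, the vector $N_\sigma$ has the same entropy as the vector of path sums. Since $3n\log(h+1)/m\le\eps/4$ and $\log h\ge\log\log n-O(1)$, for large $n$ we have
\begin{equation}\label{eq:low}
  H(N_\sigma)\ge\Big(1-\frac\eps2\Big)\frac n2\log\log n .
\end{equation}

Consider any data structure for these points, and define
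\[
  \Lambda=\sum_{b\in\Sigma^h}\lambda_{q_\sigma(b)}\in\Z^S .
\]
We have $N_\sigma=\sum_k\Lambda_kg_k$, and the generators do not depend on $\sigma$. Hence $H(N_\sigma)\le H(\Lambda)$.

We bound $H(\Lambda)$ in two ways. First, $\|\Lambda\|_1\le rQ$. Second, we apply Lemma~\ref{lem:var} to each coordinate. As $\|\lambda_q\|_2^2\le\Delta Q$, this gives $\E\|\Lambda-\E\Lambda\|_2^2\le2r\Delta Q$. By Cauchy--Schwarz, $\E\|\Lambda-\E\Lambda\|_1\le\sqrt{2r\Delta QS}$. Lemma~\ref{lem:int} then yields
\begin{equation}\label{eq:up}
  H(N_\sigma)\le S\log(11(1+\mu)),\qquad\text{where}\quad\mu=\min\Big\{\frac{rQ}S,\ \sqrt{\frac{2r\Delta Q}S}\Big\}.
\end{equation}

Put $t=(n/S)\log\log n$, so that $t\ge1/c$ and $r/S\le Kt/\log n$. If $c$ is small enough, then \eqref{eq:low} and~\eqref{eq:up} imply
\[
  \mu\ge\frac{2^{(1-\eps/2)t/2}}{11}-1\ge\frac{2^{(1-\eps/2)t/2}}{22}.
\]
The two terms in the definition of $\mu$ give
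\[
  Q\ge\frac{\log n}{22Kt}\,2^{(1-\eps/2)t/2}
  \qquad\text{and}\qquad
  \Delta Q\ge\frac{\log n}{968Kt}\,2^{(1-\eps/2)t}.
\]
We also choose $c$ so small that $2^{\eps t/4}\ge968Kt$ for all $t\ge1/c$. Then $Q\ge2^{(1-\eps)t/2}\log n$ and $\Delta Q\ge2^{(1-\eps)t}\log n$. Since $2^t=(\log n)^{n/S}$, these are (i) and (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first statement is part (i) with $\eps=1/2$. For the second, suppose that $Q\le C\log n$ with $C\ge2$. Either $S>cn\log\log n$, or part (i) gives $(\log n)^{n/(4S)}\le C$, which means $S\ge n\log\log n/(4\log C)$. The lower bound in the third statement is part (ii) with arbitrarily small $\eps$. The matching upper bound is in Appendix~\ref{app:upper}.
\end{proof}

We remark that the proof does not need the preprocessing to be linear. Give $p_j$ the weight $n^j$. The entries of $N_\sigma$ lie between $0$ and $r<n$, so the single number $\langle N_\sigma,w\rangle$ determines $N_\sigma$. Therefore the bounds hold for \emph{any} $S$ real numbers whose signed sums include all the answers for these weights.

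We also remark that~\eqref{eq:low} is essentially exact. Applying~\eqref{eq:up} to the data structure of Appendix~\ref{app:upper}, with $\ell=\log\log n$, shows that $H(N_\sigma)\le(\frac12+o(1))n\log\log n$ for every point set. Going beyond space $n\log\log n$ will therefore need more than a better choice of points.

\section{Hierarchical Color Counting on Trees}\label{sec:color}
Finally, we return to colored searching. A \emph{caterpillar} here is a rooted path, called the spine, with one leaf attached to each of its vertices.

\begin{corollary}\label{cor:color}
Theorem~\ref{thm:main} also holds, with a smaller constant $c$, for the following problems on $2n$ points on a line:
\begin{itemize}
\item weighted CRC with $n$ colors;
\item weighted HCC where $\G$ is a caterpillar with $n$ leaves.
\end{itemize}
\end{corollary}
\begin{proof}
We use the two-point reduction of Larsen and van Walderveen~\cite{LW}, as do the authors of~\cite{AKL}. Take the point set of Theorem~\ref{thm:main} for the parameter $\eps/2$, and let $R$ exceed all of its coordinates. For each point $p$, create a color with the weight of $p$, and place points of that color at $p_x-R<0$ and at $R-p_y>0$.

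Consider a dominance query $q$. Without changing $\chi_q$, we may assume that its coordinates are less than $R$ and differ from all input coordinates. The interval $[q_x-R,\ R-q_y]$ contains the color of $p$ if and only if $p_x>q_x$ or $p_y>q_y$. Its vector of colors is therefore $\mathbf 1-\chi_q$.

By adding the generator $\mathbf 1$, we turn a CRC data structure into a dominance counting data structure with space $S+1$, query time at most $Q+1\le2Q$, and the same multiplicity. As $S+1\ge n$, we have $(1-\eps/2)/(S+1)\ge(1-3\eps/4)/S$ for large $n$. The remaining slack in the exponent absorbs the factor $2$, because $(\log n)^{\eps n/(8S)}\ge2$ when $c\le\eps/8$.

For HCC, let the colors be the leaves of the caterpillar. A leaf is reachable only from itself. So deleting the spine coordinates from all generators of an HCC data structure gives a CRC data structure with the same parameters.
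\end{proof}

In contrast, if $\G$ is a path, then every nonempty answer is a prefix sum along the path, and linear space with $Q=1$ suffices. Attaching one leaf to each vertex of the path already makes logarithmic query time impossible in linear space.

\appendix
\section{The Exponent Two is Optimal}\label{app:upper}
For completeness, we recall the standard data structure (see~\cite{Afs}). Let $k\ge1$ be an integer. Store the $n$ input weights, and build a balanced binary tree on the $x$-order of the points. At each node, sort the points of its subtree by $y$-coordinate, and store the sums of the prefixes whose lengths are positive multiples of $k$. Each level of the tree contributes at most $n/k$ sums, so $S=n+O(n\log n/k)$.

The points dominated by a query form a disjoint union of $O(\log n)$ prefixes of these lists. Each prefix consists of at most one stored prefix and fewer than $k$ further points. Hence $Q=O(k\log n)$, with multiplicity one.

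Taking $k=\lceil\ell\log n\rceil$ for $\ell\ge1$ gives $S=n+O(n/\ell)$ and $Q=O(\ell\log^2n)$. With $\ell=\log\log n$, the space is $(1+o(1))n$ and the query time is $\log^{2+o(1)}n$.

\end{document}
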